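\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\dE}{\mathbb E}
\newcommand{\dC}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ent}{\operatorname{Ent}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}[remark]{Example}

\begin{document}
\title{Spectral gap for hyperbounded \\ quantum Markov operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simon and H{\o}egh-Krohn conjectured, and Miclo proved, that an ergodic
self-adjoint Markov operator which maps $L^2$ into some $L^p$, $p>2$, has a
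spectral gap. We prove the noncommutative form of this statement, for completely
positive operators over any von Neumann algebra with a faithful normal state.
For Markov operators we bound the distance from $1$ to the essential spectrum
from below, independently of the algebra, by a negative power of the norm from
$L^2$ to $L^p$. A polynomial loss is unavoidable, and the statement fails for
operators which are only positive.
\end{abstract}

\section{Introduction}
The subject of this paper is hyperboundedness, the property of mapping $L^2$
boundedly into $L^p$ for some $p>2$, and what it says about the spectrum. We refer
to \cite{BGL} for the commutative background. If a self-adjoint Markov operator on
a probability space is a contraction from $L^2$ to $L^p$, then an expansion around
the constant function shows that it has a spectral gap. This argument gives nothing
when the norm is merely finite. In 1972 Simon and H{\o}egh-Krohn \cite{SH} asked
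whether an ergodic hyperbounded operator has a gap nevertheless. For a long time
this was known only under additional assumptions, such as uniform positivity
improvement or a weak Poincar\'e inequality \cite{Aida,RW}. Miclo \cite{Miclo}
answered the question by means of the higher order Cheeger inequalities of Lee,
Oveis Gharan and Trevisan \cite{LOT}. Wang \cite{Wang} turned his theorem into a
necessary and sufficient condition, and Gl\"uck \cite{Gluck} extended it to positive
operators on $L^p$ spaces with the help of ultrapowers of Banach lattices.

The question came from quantum field theory, where it arises for fermions as well
as for bosons. The probability space is then replaced by a von Neumann algebra.
For algebras with a tracial state, Gross \cite{Gross} proved, also in 1972, that the
norm of a self-adjoint, positivity preserving and hyperbounded operator is an
eigenvalue. Noncommutative hypercontractivity and its consequences have since been
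studied in depth, see e.g.\ \cite{OZ,RX}. There are also quantum Cheeger inequalities,
for unital channels \cite{Hastings,TKRWV}, for Davies generators \cite{Basso} and for
KMS-symmetric semigroups \cite{WanWu}, but they concern the first non-zero
eigenvalue and not the essential spectrum. To our knowledge the noncommutative
Simon--H{\o}egh-Krohn problem has remained open, even for traces. The commutative
proofs use the order structure to turn many almost invariant functions into many
almost invariant functions with disjoint supports. In a noncommutative $L^2$ space
the order structure is not enough: there are positivity preserving, ergodic and
hyperbounded operators without a gap (Example~\ref{ex:spin}).

We solve the problem for completely positive operators, the class to which quantum
channels and quantum Markov semigroups belong. We show that every non-zero
completely positive hyperbounded operator $S$ satisfies
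$$\|S\|_{\ess}<\|S\|,$$
where $\|S\|_{\ess}$ is the distance from $S$ to the compact operators. In particular
the eigenvalue found by Gross is isolated and of finite multiplicity. The algebra may
be of any type, and $S$ need not be self-adjoint or commute with the modular group.
When $S$ is Markov and has norm $K$ from $L^2$ to $L^p$, we obtain
$$\|S\|_{\ess}\le 1-10^{-9}\,(2K^2)^{-7p/(p-2)}.$$
We have not tried to optimize the exponent, but the free group shows that a power of
$K$ has to appear.

\medskip
Our method does not look for disjoint supports. It multiplies vectors of low energy
together, and shows that a long random product has to concentrate on a projection of
small measure. Section~2 contains the truncation estimates which detect this
concentration. In Section~3 we prove that the energy of a product grows at most
linearly with its length. The two are combined in Section~4 into a dimension free
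lower bound on higher eigenvalues, which gives a necessary and sufficient condition
for a gap in the essential spectrum. The results stated above are proved in
Section~5. In the last section we deduce that, for ergodic semigroups,
hyperboundedness implies hypercontractivity and a defective logarithmic Sobolev
inequality implies a tight one.

\medskip
Let $\cM$ be a von Neumann algebra with a faithful normal state $\varphi$. We write
$L^p=L^p(\cM)$ for the Haagerup spaces and $\tr$ for the canonical functional on
$L^1$, see \cite{Terp}. When $\cM$ is the algebra of all operators on a Hilbert
space these are the Schatten classes and the usual trace, and no idea is lost by
reading the paper in that case. The space $L^2$ is a Hilbert space for
$\ip xy=\tr(x^*y)$, with norm $\|\cdot\|$. Let $D\in L^1$ be the density of $\varphi$
and let $\Omega=D^{1/2}$. Besides H\"older's inequality and the polar decomposition we
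use the following standard facts. The cone $L^2_+$ of positive vectors is self-dual,
and two positive vectors are orthogonal if and only if their support projections are.
If $a,b\in L^2_+$ and $a^2\le b^2$, then $a\le b$. The map
$x\mapsto|x|=(x^*x)^{1/2}$ is continuous on $L^2$. Finally
$L^2(M_n(\cM))=M_n(L^2)$, and $L^2(e\cM e)=eL^2e$ for a projection $e\in\cM$.

A bounded operator $S$ on $L^2$ is \emph{completely positive} if, acting entrywise,
it preserves the positive cone of $M_n(L^2)$ for every $n$. It then commutes with
$x\mapsto x^*$, and $S^*$ is completely positive by self-duality. It is a
\emph{Markov operator} if moreover $\|S\|\le1$ and $S\Omega=\Omega$, which forces
$S^*\Omega=\Omega$. Every normal, unital, completely positive map $\Phi$ on $\cM$
preserving $\varphi$ defines a Markov operator by
$S(D^{1/4}aD^{1/4})=D^{1/4}\Phi(a)D^{1/4}$, see \cite{GL,HJX}.

A \emph{symmetric completely positive semigroup} is a family $(e^{-tA})_{t\ge0}$ of
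completely positive operators, with $A$ self-adjoint and non-negative. It is
\emph{Markov} if $A\Omega=0$, and \emph{ergodic} if $\ker A=\dC\Omega$. The energy of
$x\in L^2$ is
$$\cE(x)=\lim_{t\to0}\frac1t\ip{x}{x-e^{-tA}x}\in[0,+\infty].$$
We denote by $\lambda_m$ the infimum of those $\varepsilon\ge 0$ for which the spectral
projection $\mathbf 1_{[0,\varepsilon]}(A)$ has rank at least $m$. As $m$ grows,
$\lambda_m$ increases to the bottom of the essential spectrum of $A$. We shall compare
it with the least energy of a vector of small support,
$$\Lambda(\delta)=\inf\big\{\cE(\zeta);\ \zeta\in L^2_+,\ \|\zeta\|=1,\
\varphi(\supp\zeta)\le\delta\big\},\qquad\delta\in(0,1].$$
In both definitions $\inf\emptyset=+\infty$. If $\zeta$ is a positive unit vector with
support $P$, then
\begin{equation}\label{eq:supp}
\ip\zeta\Omega=\ip{\zeta}{P\Omega}\le\|P\Omega\|=\varphi(P)^{1/2}.
\end{equation}

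\section{Truncation}
The first statement belongs to the theory of noncommutative Dirichlet forms
\cite{DL,GL,Cipriani}. We include its short proof.

\begin{proposition}\label{prop:bd}
Let $(e^{-tA})$ be a symmetric completely positive semigroup. For every self-adjoint
$\zeta\in L^2$ and every $x\in L^2$,
$$\cE(\zeta_+)\le\cE(\zeta)\qquad\mbox{and}\qquad\cE(|x|)+\cE(|x^*|)\le2\cE(x).$$
\end{proposition}
\begin{proof}
Let $S=e^{-tA}$ and $q(x)=\ip x{x-Sx}\ge0$. It is enough to prove the inequalities
for $q$. The first one follows from
$q(\zeta)=q(\zeta_+)+q(\zeta_-)+2\ip{\zeta_+}{S\zeta_-}$. For the second one, the
matrices
\begin{equation}\label{eq:block}
Z_\pm=\begin{pmatrix}|x^*|&\pm x\\ \pm x^*&|x|\end{pmatrix}
\end{equation}
are positive. Hence
$$0\le\ip{Z_-}{SZ_+}=\ip{|x^*|}{S|x^*|}+\ip{|x|}{S|x|}-2\ip x{Sx},$$
and it remains to note that $x$, $|x|$ and $|x^*|$ have the same norm.
\end{proof}

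Next we cut a positive vector at a multiple of $\Omega$. For functions this is the
usual way from Faber--Krahn inequalities to Nash inequalities \cite{Grigoryan}.

\begin{proposition}\label{prop:trunc}
Let $(e^{-tA})$ be a symmetric Markov semigroup, and let $s\ge1$ be such that
$\Lambda(s^{-2})\ge1$. Then for every positive unit vector $\zeta$, the vector
$r=(\zeta-s\Omega)_+$ satisfies
\begin{equation}\label{eq:T1}
\zeta\le s\Omega+r\qquad\mbox{and}\qquad\|r\|^2\le\cE(\zeta).
\end{equation}
Consequently, for every $y\in L^2$,
\begin{equation}\label{eq:T2}
\|y\|\le s\ip{|y^*|}{\Omega}+\sqrt{2\cE(y)},
\end{equation}
and for every unit vector $x\in L^2$ and every contraction $w\in\cM$,
\begin{equation}\label{eq:T3}
\|wx\|^2\le s\|w\Omega\|+\sqrt{2\cE(x)}.
\end{equation}
\end{proposition}
\begin{proof}
The first part of \eqref{eq:T1} is clear. Let $P=\supp r$, so that
$P(\zeta-s\Omega)=r$. Since $\ip r{P\zeta}=\ip r\zeta=\|r\|^2+s\ip r\Omega\ge\|r\|^2$,
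we have
$$s^2\varphi(P)=\|P\zeta-r\|^2=\|P\zeta\|^2-2\ip r{\zeta}+\|r\|^2\le1.$$
The hypothesis thus applies to $r$. Together with Proposition~\ref{prop:bd} and
$A\Omega=0$, it gives $\|r\|^2\le\cE(r)\le\cE(\zeta-s\Omega)=\cE(\zeta)$.

To prove \eqref{eq:T2} we may assume that $\|y\|=1$. Take $\zeta=|y^*|$, for which
$\cE(\zeta)\le2\cE(y)$. Pairing \eqref{eq:T1} with $\zeta$ gives
$1\le s\ip\zeta\Omega+\|r\|$, as required.

For \eqref{eq:T3} take $\zeta=|x^*|$. By H\"older's inequality,
$$\|wx\|^2=\|w\zeta\|^2\le\|w\zeta^{1/2}\|_4^2\,\|\zeta^{1/2}\|_4^2=\|w\zeta w^*\|.$$
The norm is monotone on the self-dual cone $L^2_+$. So the last quantity is at most
$\|w(s\Omega+r)w^*\|\le s\|w\Omega\|+\|r\|$.
\end{proof}

\section{Products of vectors of low energy}
Let $(e^{-tA})$ be a symmetric completely positive semigroup, and let
$h_1,\ldots,h_m$ be orthonormal self-adjoint vectors with $\cE(h_a)\le\varepsilon$ for
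all $a$. A product of the $h_a$ is not an element of $L^2$, so we first divide them by
their quadratic mean. Set
$$\xi=\Big(\frac1m\sum_{a=1}^mh_a^2\Big)^{1/2},\qquad e=\supp\xi.$$
Then $\|\xi\|=1$. The polar decomposition of the column $(h_a/\sqrt m)_a$ in
$M_m(L^2)$ provides $v_1,\ldots,v_m\in\cM$ such that
\begin{equation}\label{eq:v}
\frac{h_a}{\sqrt m}=v_a\xi=\xi v_a^*,\qquad\sum_av_a^*v_a=e,
\qquad\sum_av_a\xi^2v_a^*=\xi^2.
\end{equation}
The identity $v_a\xi=\xi v_a^*$ and the last one hold because $h_a$ is self-adjoint.
For a word $\alpha=(a_1,\ldots,a_n)$ of length $|\alpha|=n$, put
$v_\alpha=v_{a_1}\cdots v_{a_n}$, with $v_\emptyset=1$, and let $\bar\alpha$ be the
reversed word. Iterating \eqref{eq:v} gives
\begin{equation}\label{eq:words}
v_\alpha\xi v_\beta^*=v_{\alpha\bar\beta}\,\xi,\qquad
ev_\alpha\xi=v_\alpha\xi,\qquad
\sum_{|\alpha|=n}v_\alpha\xi^2v_\alpha^*=\xi^2.
\end{equation}
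In particular $\sum_{|\alpha|=n}\|v_\alpha\xi\|^2=1$. The following estimate replaces
the Leibniz rule. It does not depend on $m$ and requires no boundedness of the $h_a$.

\begin{theorem}\label{th:prod}
For every $n\ge0$,
$$\sum_{|\alpha|=n}\cE(v_\alpha\xi)\le\max(n,1)\,\varepsilon.$$
\end{theorem}
\begin{proof}
Fix $t>0$, let $S=e^{-tA}$ and
$$b_n=\sum_{|\alpha|=n}\ip{v_\alpha\xi}{S(v_\alpha\xi)}\in[0,1].$$
Let $c_0,\ldots,c_k$ be real numbers. The two matrices
$$Z=\big(v_\alpha\xi v_\beta^*\big)_{\alpha,\beta}\qquad\mbox{and}\qquad
Z'=\big(c_{|\alpha|}c_{|\beta|}\,v_\alpha\xi v_\beta^*\big)_{\alpha,\beta},$$
indexed by the words of length at most $k$, are positive. Every word of length $i+j$
can be written in exactly one way as $\alpha\bar\beta$ with $|\alpha|=i$ and
$|\beta|=j$. Complete positivity and \eqref{eq:words} therefore give
$$0\le\ip{Z'}{SZ}=\sum_{i,j=0}^kc_ic_j\,b_{i+j}.$$
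By Hamburger's theorem $b_n=\int u^n\,d\mu(u)$ for a positive measure $\mu$ on the
real line. Its mass is $b_0\le1$, and it is carried by $[-1,1]$ because its moments are
bounded. On this interval $1-u^n\le n(1-u)$. Hence for $n\ge1$,
$$1-b_n=1-b_0+\int(1-u^n)\,d\mu\le n\Big(1-b_0+\int(1-u)\,d\mu\Big)=n(1-b_1).$$
We also have $1-b_0\le1-b_1$. We divide by $t$ and let $t$ tend to $0$. Then
$(1-b_n)/t$ tends to $\sum_{|\alpha|=n}\cE(v_\alpha\xi)$, and for $n=1$ this sum is
$\frac1m\sum_a\cE(h_a)\le\varepsilon$.
\end{proof}

\section{Higher eigenvalues and small supports}
We keep the notation of Section~3, and assume now that the semigroup is Markov and
that $\Lambda(s^{-2})\ge1$ for some $s\ge1$. For $c\in\dC^m$ let $v(c)=\sum_ac_av_a$.
This is a contraction when $c$ is a unit vector, since
$v(c)^*v(c)\le|c|^2\sum_av_a^*v_a$. Let $V=v(g)$, where $g$ is a standard complex
Gaussian vector, normalized by $\dE|g_a|^2=1$. For $x\in L^2$ we set
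$$F(x)=\|x\|\,\ip{|x|}{\Omega},\qquad\Delta(x)=F(x)-\dE F(Vx),$$
and we denote by $G(x)$ the $m\times m$ Gram matrix with entries $\ip{v_ax}{v_bx}$.
Finally, let $Q$ be the spectral projection of $G(\Omega)$ for the eigenvalues larger
than $s^{-10}/400$. As $\Tr G(\Omega)=\varphi(e)\le1$, we have
\begin{equation}\label{eq:rank}
\Tr Q\le400\,s^{10}.
\end{equation}

The next proposition says that multiplication by $V$ lowers $F$ by a definite amount,
unless the energy is large or $G(x)$ puts weight on the range of $Q$. It is in the spirit
of the theorem of Maassen and K\"ummerer \cite{MK} on the purification of quantum
trajectories. Gaussian combinations of eigenvectors are familiar from the commutative
theory \cite{LOT,LRTV}, where a single combination is truncated.

\begin{proposition}\label{prop:step}
Let $x\in L^2$ satisfy $ex=x$. Then $\Delta(x)\ge0$ and
\begin{equation}\label{eq:step}
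\|x\|^2\le1000\,s^5\Delta(x)+5000\,s^8\big(\cE(x)+\dE\,\cE(Vx)\big)
+50\,s^4\Tr\big(QG(x)\big).
\end{equation}
\end{proposition}
\begin{proof}
All the terms are homogeneous of degree two, so we assume that $\|x\|=1$. Let $y=Vx$
and $G=G(x)$. By \eqref{eq:v} we have $\dE\,y^*y=x^*ex=x^*x$, and in particular
$\Tr G=\dE\|y\|^2=1$. We shall estimate from both sides the quantity
$$d=\Big(\dE\,\big\|\,|y|-\|y\|\,|x|\,\big\|^2\Big)^{1/2}.$$

We begin with an upper bound. Let $z=\dE\big(\|y\|\,|y|\big)\in L^2_+$. In $L^1$ one has
$$0\le\dE\big(|y|-\|y\|z\big)^2=|x|^2-z^2,$$
so the vector $\eta=|x|-z$ is positive. Hence $\Delta(x)=\ip\eta\Omega\ge0$. Expanding
the square shows that $d^2=2\ip\eta{|x|}$. Since
$\eta=\dE\big(\|y\|\,(\|y\|\,|x|-|y|)\big)$, the Cauchy--Schwarz inequality gives
$\|\eta\|\le d$. We apply \eqref{eq:T1} to $\zeta=|x|$, pair it with the positive
vector $\eta$ and use $\cE(|x|)\le2\cE(x)$. We get
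$d^2\le2s\Delta(x)+2d\sqrt{2\cE(x)}$, and therefore
\begin{equation}\label{eq:upper}
d\le\sqrt{2s\Delta(x)}+2\sqrt{2\cE(x)}.
\end{equation}

For the lower bound, put $R(u)=u^*u-\|u\|^2x^*x\in L^1$ for $u\in L^2$. The inequality
$\|a^2-b^2\|_1\le\|a-b\|(\|a\|+\|b\|)$, with $a=|y|$ and $b=\|y\|\,|x|$, yields
$\dE\|R(y)\|_1\le2d$. Let $y'$ be an independent copy of $y$. By polarization,
$$y^*y'-\ip y{y'}\,x^*x
=\frac12\sum_{\omega\in\{1,i,-1,-i\}}\bar\omega\,R\Big(\frac{y+\omega y'}{\sqrt2}\Big).$$
Each of the four vectors $(y+\omega y')/\sqrt2$ has the same law as $y$. Moreover
$\dE|\ip y{y'}|^2=\Tr G^2\le\|G\|_{\op}$. It follows that
$$\dE\|y^*y'\|_1\le4d+\|G\|_{\op}^{1/2}.$$
On the other hand, write $y=|y^*|U$ and $y'=|y'^*|U'$ for the polar decompositions.
Then $Uy^*y'U'^*=|y^*|\,|y'^*|$, so $\|y^*y'\|_1\ge\ip{|y^*|}{|y'^*|}$. By independence
the expectation of the right-hand side is $\big\|\dE|y^*|\big\|^2$. As $\Omega$ is a unit
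vector, we arrive at
\begin{equation}\label{eq:lower}
\big(\dE\ip{|y^*|}{\Omega}\big)^2\le4d+\|G\|_{\op}^{1/2}.
\end{equation}

It remains to bound $\|G\|_{\op}$. If $c\in\dC^m$ is a unit vector with $Qc=0$, then
$\|v(c)\Omega\|^2=\ip c{G(\Omega)c}\le s^{-10}/400$, and \eqref{eq:T3} gives
$$\ip c{Gc}=\|v(c)x\|^2\le\frac{s^{-4}}{20}+\sqrt{2\cE(x)}.$$
Writing $G=G^{1/2}QG^{1/2}+G^{1/2}(1-Q)G^{1/2}$, we see that $\|G\|_{\op}$ is at most
$\|QGQ\|_{\op}+\|(1-Q)G(1-Q)\|_{\op}$. Thus
\begin{equation}\label{eq:gram}
\|G\|_{\op}\le\Tr(QG)+\frac{s^{-4}}{20}+\sqrt{2\cE(x)}.
\end{equation}

Suppose now that \eqref{eq:step} fails. Then each of its three non-negative terms is
less than $1$, so that $2s\Delta(x)\le0.002\,s^{-4}$, while
$$\sqrt{2\cE(x)},\qquad\sqrt{2\,\dE\,\cE(y)},\qquad\Tr(QG)$$
are all at most $0.02\,s^{-4}$. Since $s\ge1$, \eqref{eq:upper} gives
$4d\le0.34\,s^{-2}$, and \eqref{eq:gram} gives $\|G\|_{\op}^{1/2}\le0.3\,s^{-2}$. By
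\eqref{eq:lower}, $s\,\dE\ip{|y^*|}\Omega\le0.8$. Taking expectations in
\eqref{eq:T2}, we obtain $\dE\|y\|\le0.82$. However, if $\mu_1,\ldots,\mu_m$ are the
eigenvalues of $G$, whose sum is $1$, then
$$\dE\|y\|=\dE\Big(\sum_a\mu_a|g_a|^2\Big)^{1/2}\ge\sum_a\mu_a\,\dE|g_a|
=\frac{\sqrt\pi}2>0.88.$$
This contradiction proves \eqref{eq:step}.
\end{proof}

We can now prove our main estimate. Its constants do not depend on the algebra or on
the state.

\begin{theorem}\label{th:main}
Let $(e^{-tA})$ be a symmetric Markov semigroup. For every $\delta\in(0,1]$ and every
integer $m\ge10^5\,\delta^{-7}$,
$$\lambda_m\ge10^{-8}\,\delta^7\,\Lambda(\delta).$$
\end{theorem}
\begin{proof}
We may divide $A$ by any positive real number not exceeding $\Lambda(\delta)$. So it is
enough to show that $\Lambda(\delta)\ge1$ implies $\lambda_m\ge10^{-8}\delta^7$. Let
$s=\delta^{-1/2}$, and let $\varepsilon$ be such that $\mathbf 1_{[0,\varepsilon]}(A)$
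has rank at least $m$. The range of this projection is stable under $x\mapsto x^*$.
It therefore contains $m$ orthonormal self-adjoint vectors $h_a$, and
$\cE(h_a)\le\varepsilon$. We apply the preceding construction to them.

Let $V_1,V_2,\ldots$ be independent copies of $V$, and set $x_0=\xi$ and
$x_n=V_n\cdots V_1\xi$. The vector $x_n$ is a combination of the $v_\alpha\xi$ with
$|\alpha|=n$, and its coefficients are orthonormal random variables. From
\eqref{eq:words} and Theorem~\ref{th:prod} we get
$$ex_n=x_n,\qquad\dE\,x_nx_n^*=\xi^2,\qquad\dE\,\cE(x_n)\le\max(n,1)\,\varepsilon.$$
In particular $\dE\|x_n\|^2=1$. The entries of $G(x)$ are $\tr(v_a^*v_b\,xx^*)$, so
$\dE\,G(x_n)=G(\xi)$. By the orthonormality of the $h_a$, this is $1/m$ times the
identity matrix. Finally, for every $k\ge1$,
$$\sum_{n=0}^{k-1}\dE\,\Delta(x_n)=F(\xi)-\dE F(x_k)\le1.$$
We apply \eqref{eq:step} to $x_n$, take expectations and average over $0\le n<k$.
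In view of \eqref{eq:rank}, the result is
$$1\le\frac{1000\,s^5}k+10^4s^8k\,\varepsilon+\frac{2\cdot10^4s^{14}}m.$$
The last term is at most $1/5$. We choose $k=\lceil3000\,s^5\rceil\le3001\,s^5$, so that
the first one is at most $1/3$. Then $3001\cdot10^4s^{13}\varepsilon\ge7/15$, whence
$\varepsilon\ge10^{-8}s^{-13}\ge10^{-8}\delta^7$.
\end{proof}

\begin{corollary}\label{cor:crit}
For a symmetric Markov semigroup, the following are equivalent:
\begin{description}
\item{$(i)$} $0$ belongs to the essential spectrum of $A$;
\item{$(ii)$} $\Lambda(\delta)=0$ for every $\delta\in(0,1]$;
\item{$(iii)$} there is a weakly null sequence of positive unit vectors $\zeta_n$ with
$\cE(\zeta_n)\to0$.
\end{description}
In particular, an ergodic semigroup has a spectral gap if and only if
$\Lambda(\delta)>0$ for some $\delta$.
\end{corollary}
\begin{proof}
Under $(i)$ all the $\lambda_m$ vanish, and $(ii)$ follows from
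Theorem~\ref{th:main}. Under $(ii)$, \eqref{eq:supp} provides positive unit vectors with
$\cE(\zeta_n)\to0$ and $\ip{\zeta_n}\Omega\to0$. A weak limit point of this sequence
is positive and orthogonal to $\Omega$. It is zero because $\supp\Omega=1$, and $(iii)$
follows. If $(i)$ fails, the projection $\Pi$ onto $\ker A$ has finite rank and
$\cE(x)\ge\gamma\|x-\Pi x\|^2$ for some $\gamma>0$ and all $x$. This excludes $(iii)$.
\end{proof}

Both powers of $\delta$ in Theorem~\ref{th:main} are needed, though presumably not
with the exponent $7$. In all our examples $\varphi$ is a trace, and we identify $L^p$
with the usual tracial space, in which $\Omega=1$.

\begin{example}
Let $\cM=M_n(\dC)$ and $A=0$. Then $\Lambda(\delta)=+\infty$ for $\delta<1/n$, while
$\lambda_{n^2}=0$. So the condition on $m$ must be of order at least $\delta^{-2}$.
\end{example}

\begin{example}\label{ex:free}
Let $\cM$ be the von Neumann algebra of the free group with countably many generators.
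Let $\Pi_k$ be the projection of $L^2$ onto the span of the reduced words of length $k$,
and $A=\sum_kk\,\Pi_k$. Haagerup \cite{Haagerup} proved that $(e^{-tA})$ is a Markov
semigroup and that $\|\Pi_kx\|_\infty\le(k+1)\|x\|$. Here $\lambda_m=1$ for all
$m\ge2$. If $\zeta$ is a positive unit vector with $\varphi(\supp\zeta)\le\delta$, then
duality and \eqref{eq:supp} give $\|\Pi_k\zeta\|\le(k+1)\sqrt\delta$. Hence
$\cE(\zeta)\ge n(1-n^3\delta)$ for every $n\ge 1$, and $\Lambda(1/(2n^3))\ge n/2$. However
large $m$ is, the factor $\delta^7$ cannot be replaced by anything of larger order than
$\delta^{1/3}$. By contrast, the commutative inequalities of \cite{LOT,LRTV} lose only a
logarithm.
\end{example}

\section{Hyperbounded operators}
Let $2<p\le\infty$ and $\theta=1-2/p$. The space $L^p$ is embedded in $L^2$ by
$\iota_p(a)=D^{\theta/4}aD^{\theta/4}$. An operator $S$ on $L^2$ is \emph{hyperbounded}
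if, for some such $p$, one has $S=\iota_p\circ\tilde S$ with $\tilde S:L^2\to L^p$
bounded. We write $\|S\|_{2\to p}$ for the norm of $\tilde S$. Let $p'$ be the conjugate
exponent. By Kosaki's interpolation theorem \cite{Kosaki}, every $\zeta\in L^2$ satisfies
$$\|D^{\theta/4}\zeta D^{\theta/4}\|_{p'}
\le\|\zeta\|^{1-\theta}\,\|D^{1/4}\zeta D^{1/4}\|_1^{\theta}.$$
When $\zeta$ is positive, the last norm is equal to $\ip\zeta\Omega$. H\"older's
inequality then shows that, for every positive unit vector $\zeta$,
\begin{equation}\label{eq:hyp}
\|S^*\zeta\|=\sup_{\|x\|=1}\big|\tr\big(D^{\theta/4}\zeta D^{\theta/4}\,\tilde Sx\big)\big|
\le\|S\|_{2\to p}\,\ip\zeta\Omega^{\theta}.
\end{equation}

The next statement is the noncommutative form of the Simon--H{\o}egh-Krohn conjecture.

\begin{theorem}\label{th:markov}
Let $S$ be a Markov operator with $K=\|S\|_{2\to p}<\infty$, and let
$N=(2K^2)^{7/\theta}$. Then the spectral projection of $(SS^*)^{1/2}$ for the interval
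$(1-10^{-9}/N,1]$ has rank less than $10^5N$. In particular
$$\|S\|_{\ess}\le1-\frac{10^{-9}}N.$$
If $S$ is self-adjoint and its only fixed vectors are the multiples of $\Omega$, then
there is $\gamma>0$ such that $\ip x{Sx}\le(1-\gamma)\|x\|^2$ for all $x\perp\Omega$.
\end{theorem}
\begin{proof}
The operator $A=1-SS^*$ generates the symmetric Markov semigroup $e^{-t}e^{tSS^*}$.
Since $S\Omega=\Omega$ we have $K\ge1$, so $\delta=(2K^2)^{-1/\theta}$ belongs to
$(0,1)$. By \eqref{eq:supp} and \eqref{eq:hyp},
$\Lambda(\delta)\ge1-K^2\delta^{\theta}=1/2$. Theorem~\ref{th:main} with
$m=\lceil10^5N\rceil$ gives $\lambda_m\ge5\cdot10^{-9}/N$. Thus the spectral projection
of $A$ for $[0,2\cdot10^{-9}/N]$ has rank at most $m-1$, and it dominates the projection
in the statement. The bound on $\|S\|_{\ess}$ follows. If $S$ is self-adjoint, this bound
shows that $1$ is isolated in its spectrum, which is the last claim.
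\end{proof}

\begin{remark}
The same proof extends Wang's tail condition \cite{Wang}. Assume that $S$ is Markov and
that, for some $R>0$ and $\vartheta<1$, one has $\|(S\eta-R\Omega)_+\|\le\vartheta$ for
all positive unit vectors $\eta$. If $\zeta$ is a positive unit vector, then $S^*\zeta$ is
positive, so $\|S^*\zeta\|=\sup_\eta\ip\zeta{S\eta}\le R\ip\zeta\Omega+\vartheta$. Hence
$\Lambda(\delta)>0$ for $A=1-SS^*$ and small $\delta$, and $\|S\|_{\ess}<1$.
\end{remark}

In the situation considered by Gross \cite{Gross}, no invariant vector is given in
advance. The qualitative conclusion remains true.

\begin{theorem}\label{th:general}
Every non-zero, completely positive and hyperbounded operator $S$ on $L^2$ satisfies
$\|S\|_{\ess}<\|S\|$.
\end{theorem}
\begin{proof}
We may assume that $\|S\|=1$. Let $T=SS^*$ and $A=1-T$. Then $(e^{-tA})$ is a symmetric
completely positive semigroup, and we have to show that $0$ is not in the essential
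spectrum of $A$. By \eqref{eq:hyp},
\begin{equation}\label{eq:null}
\cE(\zeta_n)\to1\quad\mbox{for every weakly null sequence of positive unit vectors.}
\end{equation}
The projection $\Pi$ onto $\ker A$ is the strong limit of $T^n$, so the vector
$\Omega'=\Pi\Omega$ is positive. Let $f_1=\supp\Omega'$ and $f_2=1-f_1$. The space $L^2$
is the orthogonal sum of the four corners $H_{ij}=f_iL^2f_j$.

We first check that $T$ preserves each corner. The positive vectors of $H_{22}$ are the
positive vectors orthogonal to $\Omega'$. Those of $H_{11}$ are the positive vectors
orthogonal to all positive vectors of $H_{22}$. As $T$ is self-adjoint, preserves
positivity and fixes $\Omega'$, it preserves these two cones. Now let $x\in H_{ij}$, and
let $Z_+$ be the matrix defined in \eqref{eq:block}. The diagonal entries of the positive
matrix $TZ_+$ lie in $H_{ii}$ and $H_{jj}$. Therefore its entry $Tx$ lies in $H_{ij}$.

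Next we claim that $\cE(x)\ge\gamma\|x\|^2$ on $H_{22}$, $H_{12}$ and $H_{21}$, for some
$\gamma>0$. Otherwise one of these spaces contains unit vectors $x_n$ with
$\cE(x_n)\to0$. Taking $\zeta_n=|x_n|$ or $\zeta_n=|x_n^*|$, we get positive unit vectors
of $H_{22}$, and $\cE(\zeta_n)\to0$ by Proposition~\ref{prop:bd}. A weak limit point
$\zeta$ is positive and belongs to $H_{22}\cap\ker A$. Hence
$\ip\zeta\Omega=\ip{\Pi\zeta}\Omega=\ip\zeta{\Omega'}=0$, and $\zeta=0$. This contradicts
\eqref{eq:null}.

It remains to treat $H_{11}=L^2(f_1\cM f_1)$. If it is not zero, the restriction of
$(e^{-tA})$ to this space is a symmetric Markov semigroup for the faithful state with
density $\Omega'^2/\|\Omega'\|^2$. By \eqref{eq:null} and Corollary~\ref{cor:crit}, the
essential spectrum of its generator does not contain $0$.
\end{proof}

\begin{example}
In Example~\ref{ex:free}, let $S=e^{-A/n}$ with $n\ge1$. For every $p$, Haagerup's
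inequality gives
$$K^2=\|S\|_{2\to p}^2\le\sum_{k\ge0}(k+1)^2e^{-2k/n}\le Cn^3$$
with an absolute constant $C$. On the other hand $\|S\|_{\ess}=e^{-1/n}$. So
$1-\|S\|_{\ess}\le1/n\le C^{1/3}K^{-2/3}$, and the polynomial dependence on $K$ in
Theorem~\ref{th:markov} is unavoidable.
\end{example}

\begin{example}\label{ex:spin}
Complete positivity cannot be weakened to positivity. Let $(\gamma_i)_{i\ge1}$ be
anticommuting self-adjoint unitaries generating the hyperfinite $\mathrm{II}_1$ factor.
Together with $1$ they form an orthonormal family, and
$\|\sum_ic_i\gamma_i\|_\infty=|c|$ for real $c\in\ell^2$. We perturb the positive
projection onto their span, studied by Effros and St{\o}rmer \cite{ES}, by setting
$$Sx=\varphi(x)1+\sum_{i\ge1}\Big(1-\frac1i\Big)\varphi(\gamma_ix)\,\gamma_i.$$
If $x$ is positive, the real sequence $(\varphi(\gamma_ix))_i$ has Euclidean norm at most
$\varphi(x)$, and so $Sx$ is positive. Moreover $S$ is a self-adjoint contraction,
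$\|S\|_{2\to\infty}\le\sqrt3$, and its fixed vectors are the multiples of $1$. But its
eigenvalues $1-1/i$ accumulate at $1$.
\end{example}

\section{Hypercontractivity and logarithmic Sobolev inequalities}
Once a spectral gap is available, the defect in a functional inequality can be removed
by the classical arguments of Glimm \cite{Glimm} and Rothaus \cite{Rothaus}; see
\cite{OZ} for their use in quantum spin systems. In our generality they follow from the
convexity inequality of Ricard and Xu \cite{RX}, which we need only for the conditional
expectation onto the scalars. For $a\in L^q$ let $\ell(a)=\tr(aD^{1-1/q})$. If $1<q\le2$,
then
\begin{equation}\label{eq:RX}
\|a\|_q^2\ge|\ell(a)|^2+(q-1)\,\|a-\ell(a)D^{1/q}\|_q^2,
\end{equation}
and the reverse inequality holds for $2\le q<\infty$. Below we write
$x^\circ=x-\ip\Omega x\Omega$.

\begin{corollary}
Let $(e^{-tA})$ be an ergodic symmetric Markov semigroup, and let $2<p<\infty$. If
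$\|e^{-t_0A}\|_{2\to p}$ is finite for some $t_0>0$, then $\|e^{-tA}\|_{2\to p}=1$ for
all large enough $t$.
\end{corollary}
\begin{proof}
Let $K=\|e^{-t_0A}\|_{2\to p}$. Theorem~\ref{th:markov} shows that $\lambda_2>0$. For
$t\ge t_0$ write $e^{-tA}x=\iota_p(a)$. Then $\ell(a)=\ip\Omega x$ and
$\iota_p(a-\ell(a)D^{1/p})=e^{-tA}x^\circ$. By the reverse form of \eqref{eq:RX},
$$\|a\|_p^2\le|\ip\Omega x|^2+(p-1)K^2e^{-2\lambda_2(t-t_0)}\|x^\circ\|^2.$$
For large $t$ this is at most $\|x\|^2$, and $x=\Omega$ gives equality.
\end{proof}

For a non-zero self-adjoint $\zeta\in L^2$, let $\ent(\zeta^2)$ be $\|\zeta\|^2$ times
Araki's relative entropy, with respect to $\varphi$, of the state with density
$\zeta^2/\|\zeta\|^2$. We set $\ent(0)=0$.

\begin{theorem}
Let $(e^{-tA})$ be a symmetric Markov semigroup. Assume that there are $c>0$ and $b\ge0$
such that
$$\ent(\zeta^2)\le c\,\cE(\zeta)+b\,\|\zeta\|^2\qquad\mbox{for all }\zeta\in L^2_+.$$
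Then $\lambda_m\ge10^{-8}e^{-7(b+1)}/c$ for all $m\ge10^5e^{7(b+1)}$. If the semigroup is
ergodic, then $\lambda_2>0$ and
$$\ent(\zeta^2)\le\Big(c+\frac{b+2}{\lambda_2}\Big)\cE(\zeta)
\qquad\mbox{for all }\zeta\in L^2_+.$$
\end{theorem}
\begin{proof}
Let $\zeta$ be a positive unit vector with support $P$. Relative entropy decreases under
restriction to the algebra spanned by $P$ and $1-P$, so
$\ent(\zeta^2)\ge\log(1/\varphi(P))$. Hence $\Lambda(e^{-b-1})\ge1/c$. The bound on
$\lambda_m$ follows from Theorem~\ref{th:main}, and in the ergodic case it implies that
$\lambda_2>0$.

For $1<q<2$ and self-adjoint $\zeta$, put $n_q(\zeta)=\|\zeta D^{1/q-1/2}\|_q^2$, which is
at most $\|\zeta\|^2$. When $\|\zeta\|=1$ one has $n_q(\zeta)=\exp(-\frac{2-q}qR_q)$,
where $R_q$ is the sandwiched R\'enyi divergence of order $q/2$ of $\zeta^2$ with respect
to $\varphi$. As $q$ increases to $2$, $R_q$ increases to the relative entropy
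\cite{BST,Jencova}. By homogeneity,
$$\ent(\zeta^2)=\lim_{q\uparrow2}\frac2{2-q}\big(\|\zeta\|^2-n_q(\zeta)\big)$$
for every self-adjoint $\zeta$. Inequality \eqref{eq:RX} for $a=\zeta D^{1/q-1/2}$ reads
$n_q(\zeta)\ge\ip\Omega\zeta^2+(q-1)n_q(\zeta^\circ)$. Therefore
$$\|\zeta\|^2-n_q(\zeta)\le\|\zeta^\circ\|^2-n_q(\zeta^\circ)+(2-q)\|\zeta^\circ\|^2.$$
In the limit we obtain Rothaus' inequality
$\ent(\zeta^2)\le\ent(|\zeta^\circ|^2)+2\|\zeta^\circ\|^2$. We apply the hypothesis to
$|\zeta^\circ|$. Since $\cE(|\zeta^\circ|)\le\cE(\zeta^\circ)=\cE(\zeta)$ by
Proposition~\ref{prop:bd}, and $\|\zeta^\circ\|^2\le\cE(\zeta)/\lambda_2$, the claim follows.
\end{proof}

\end{document}
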